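\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\br}{\mathbf r}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\bg}{\mathbf g}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\rd}{\mathrm d}
\newcommand{\re}{\mathrm e}
\newcommand{\ri}{\mathrm i}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}

\title[Van der Waals force between 2-d homogeneous materials]{The van der Waals force between two-dimensional homogeneous materials}
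\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two parallel homogeneous slabs at distance $D$, described by the many-body Schr\"odinger operator with Coulomb interactions. Mean-field theory predicts that they do not interact, and summing the $r^{-6}$ attraction between atoms predicts a binding energy of order $D^{-4}$ per unit surface. We prove that for symmetric slabs, at every density and uniformly in the size of the system, the binding energy per unit surface is at least of order $D^{-5/2}$. When the slabs carry the same charge, our bound has the constant predicted by plasmon theory. For slabs of zero width we also prove the corresponding bound on the force. Nothing is assumed about the phase of the electrons.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Layered materials are held together by forces between neutral sheets~\cite{GG}. The simplest model of a layer is a homogeneous slab, whose positive charge depends only on the height. Gontier, Lahbabi and Maichine~\cite{GLM} studied it in the Thomas--Fermi and reduced Hartree--Fock models, with the aim of describing what happens far from a two-dimensional material; see also~\cite{CCS,GLM2,CGP}. In these two models, neutral slabs which do not share electrons exert no force on each other. Indeed, by convexity the densities depend only on the height, and neutral charges of this form do not interact. The long-range force comes from correlations.

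For finite systems this force is well understood. Lieb and Thirring~\cite{LT} proved that any two neutral molecules, suitably oriented, bind with an energy at least of order $D^{-6}$, and asymptotic expansions were obtained in~\cite{MS,AS}. A molecule facing a plate, modelled by image charges, is treated in~\cite{ABH}. These results concern a fixed number of electrons. Summing the $r^{-6}$ law over two infinite planes would give $D^{-4}$ per unit surface.

For two electron gases, physicists predict instead a binding energy proportional to $D^{-5/2}$, which comes from the zero-point motion of the plasmons~\cite{TA,SB,BS,DWR}. This has become a benchmark for van der Waals density functionals~\cite{DWR}. Its derivation uses the random phase approximation, whose mathematical justification is available in mean-field scalings~\cite{BNPSS,CHN}. Its validity at low density has been questioned on the basis of quantum Monte Carlo computations~\cite{DN}. To our knowledge, no rigorous result on this law was known for the Schr\"odinger equation.

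\medskip

In this work we prove that the true attraction is at least as strong as the predicted one. Let $e_L(D)$ be the interaction energy per unit surface of two symmetric slabs of side $L$, each with charge $Z$ per unit surface and with electrons confined to the slab. We show that, for every $Z>0$,
\[
\limsup_{D\to\infty}\ \limsup_{L\to\infty}\ D^{5/2}e_L(D)\le -c_{\rm pl}\sqrt Z ,
\]
where $c_{\rm pl}\approx0.01256$ is the plasmon constant. The same power of $D$ holds for unequal charges. In particular, the pairwise $D^{-4}$ law is false for these systems, whether the electrons form a liquid or a Wigner crystal. Like the theorem of Lieb and Thirring, our result is one-sided: we do not prove that the attraction cannot be stronger.

The proof starts from Earnshaw's observation that the Coulomb potential is harmonic. It follows that $e_L''(D)$ is a sum of three non-positive second-order responses, one for each direction in which a slab can be moved. To bound them, we deform the exact ground state by a slowly varying displacement of the electrons, which depends on their positions. This uses the collective coordinates of Bohm and Pines~\cite{BP}; displaced electrons also appear in the trial state of~\cite{LT}. The resulting energy involves the unknown fluctuations of the density and of the current. We bound the latter from above by the third-moment sum rule~\cite{Puff}, and the former from below by the uncertainty principle, in the spirit of~\cite{Feynman,PS}. Both bounds go in the right direction. The main difficulty is that the only a priori information on the ground state is a bound on its energy. We therefore truncate the displacement, in a way which preserves the sign of the energy gain.

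The model and the results are presented in Section~\ref{sec:main}. In Section~\ref{sec:red} we reduce the theorems to an estimate on a second derivative. Section~\ref{sec:gs} contains the bounds on the ground state, and the trial state is analyzed in Section~\ref{sec:trial}.

\section{Main results}\label{sec:main}

\subsection{The model}
We use atomic units and write $\br=(x,z)$, with $x\in\Lambda_L:=(\R/L\Z)^2$ and $z\in\R$. As in~\cite[Proposition 3.1]{GLM}, the Coulomb kernel is
\[
G_L(x,z):=-\frac{2\pi}{L^2}|z|+G^0_L(x,z),\qquad
G_L^0(x,z):=\frac{2\pi}{L^2}\sum_{k\in\frac{2\pi}L\Z^2\setminus\{0\}}\frac{\re^{-|k||z|}}{|k|}\re^{\ri k\cdot x}.
\]
The slab $a\in\{1,2\}$ has a half-width $w_a\ge0$ and a nuclear profile $\mu_a$, which is a positive measure on $[-w_a,w_a]$ with mass $Z_a>0$. It contains $N_a=Z_aL^2$ electrons, and we only consider those $L$ for which $N_1$ and $N_2$ are integers. Up to a constant, its Hamiltonian is
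\[
H_a:=\sum_{i=1}^{N_a}\Big(-\frac12\Delta_i+2\pi\int|z_i-z|\,\rd\mu_a(z)\Big)+\sum_{i<i'}G_L(\br_i-\br_{i'}).
\]
It acts on $\bigwedge^{N_a}L^2(\Lambda_L\times(-w_a,w_a);\mathbb C^2)$, with Dirichlet conditions on the two walls. When $w_a=0$ the electrons move in $\Lambda_L$ and all $z_i$ vanish. This is the two-dimensional jellium, which we call a \emph{sheet}.

We place the second slab at height $D>w_1+w_2$, and measure the heights of the electrons from the middle of their own slab. By neutrality, the first term of $G_L$ does not contribute to the interaction between the slabs, which equals
\begin{equation}\label{eq:WD}
W_D:=\frac{2\pi}{L^2}\sum_{k\ne0}\frac{\re^{-|k|D}}{|k|}\sum_{i\in\text{slab }1}\ \sum_{i'\in\text{slab }2}\re^{|k|(z_i-z_{i'})}\re^{\ri k\cdot(x_i-x_{i'})}.
\end{equation}
All our Hamiltonians have compact resolvent. The \emph{interaction energy per unit surface} is
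\[
e_L(D):=\frac1{L^2}\Big(\min\sigma(H_1+H_2+W_D)-\min\sigma(H_1)-\min\sigma(H_2)\Big).
\]

\subsection{Main results for slabs}
We first record that the force is never repulsive (see Section~\ref{ssec:concave} for the proof).

\begin{proposition}\label{prop:concave}
For every $L$, the function $e_L$ is concave and non-decreasing on $(w_1+w_2,\infty)$, and tends to $0$ at infinity.
\end{proposition}

For two sheets with charge $Z$, the predicted plasmon frequencies are $\sqrt{2\pi Z|k|(1\pm\re^{-|k|D})}$. Their zero-point energy per unit surface, counted from its value at $D=\infty$, is $-c_{\rm pl}\sqrt Z D^{-5/2}$, where
\begin{equation}\label{eq:cpl}
c_{\rm pl}:=\frac12\int_{\R^2}\sqrt{2\pi|q|}\Big(2-\sqrt{1+\re^{-|q|}}-\sqrt{1-\re^{-|q|}}\Big)\frac{\rd q}{(2\pi)^2}\approx0.01256 .
\end{equation}
Our main result is the following.

\begin{theorem}[Binding energy]\label{th:energy}
Assume that $\mu_1$ and $\mu_2$ are even. There is a constant $c>0$, depending only on $Z_1$ and $Z_2$, such that the following holds. For every $\varepsilon\in(0,1)$ there is $D_0$ such that
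\[
\boxed{\ e_L(D)\le-(1-\varepsilon)\frac{c}{D^{5/2}}\qquad\text{for all }D\ge D_0\text{ and }L\ge D_0D.\ }
\]
If $Z_1=Z_2=Z$, then $c=c_{\rm pl}\sqrt Z$.
\end{theorem}

The constant $c$ is given in~\eqref{eq:c}. It does not depend on the widths or on the profiles, which only affect $D_0$.

\subsection{Main result for sheets}
For sheets, the bound may be differentiated twice.

\begin{theorem}[Force]\label{th:force}
Assume that $w_1=w_2=0$, and let $c$ be as in Theorem~\ref{th:energy}. For every $\varepsilon\in(0,1)$ there is $D_0$ such that, on the interval $D_0<D<L/D_0$,
\[
\boxed{\ e_L'(D)\ge(1-\varepsilon)\,\frac52\,\frac c{D^{7/2}}\qquad\text{and}\qquad e_L''(D)\le-(1-\varepsilon)\,\frac{35}4\,\frac c{D^{9/2}}.\ }
\]
The first inequality holds for both one-sided derivatives, and the second one in the sense of distributions.
\end{theorem}

Both theorems are proved in Section~\ref{ssec:deduce}.

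\begin{remark}
The walls are a real difference with the models of~\cite{GLM}, where electrons may go arbitrarily far from the slab. They correspond to the quantum wells for which the law was predicted in~\cite{SB}. Their width is arbitrary but fixed.
\end{remark}

\section{Reduction to a curvature estimate}\label{sec:red}

\subsection{Concavity: Proof of Proposition~\ref{prop:concave}}\label{ssec:concave}
Translating the second slab by a small $\bb\in\R^3$ multiplies the term $k$ in~\eqref{eq:WD} by $\re^{-|k|b_3-\ri k\cdot(b_1,b_2)}$. The resulting interaction $W(\bb)$ is thus harmonic in $\bb$. The corresponding ground state energy $E(\bb)$ depends only on $b_3$, since $H_2$ commutes with horizontal translations. Hence
\begin{equation}\label{eq:earnshaw}
E(s\be_3)+E(-s\be_3)-2E(0)=\sum_{j=1}^3\big(E(s\be_j)+E(-s\be_j)-2E(0)\big).
\end{equation}
Use a ground state $\Psi$ at $\bb=0$ as a trial state for each $E(\pm s\be_j)$. The right side is then at most $s^2\langle\Psi,\Delta_\bb W(0)\Psi\rangle+O(s^3)=O(s^3)$. By Schwarz's criterion, a continuous function $f$ satisfying $\limsup_{s\to0}s^{-2}(f(t+s)+f(t-s)-2f(t))\le0$ at every point is concave. So $e_L$ is concave. It tends to $0$ because $\|W_D\|\to0$ at fixed $L$, and is therefore non-decreasing. \qed

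\subsection{Proof of Theorems~\ref{th:energy} and~\ref{th:force}}\label{ssec:deduce}
Define $\widetilde W_D$ and $\widetilde e_L$ by replacing $\re^{|k|(z_i-z_{i'})}$ with $\cosh(|k|z_i)\cosh(|k|z_{i'})$ in~\eqref{eq:WD}. The proof of Proposition~\ref{prop:concave} applies to $\widetilde e_L$. For sheets, $\widetilde e_L=e_L$. For even profiles, the reflections of the two slabs commute with $H_1+H_2$, and $\widetilde W_D$ is the average of $W_D$ over these reflections. The ground state energy is a concave function of the Hamiltonian, so $e_L\le\widetilde e_L$. The rest of the paper is devoted to the next statement.

\begin{proposition}\label{prop:key}
For every $\varepsilon\in(0,1)$ there is $D_0$ such that $\widetilde e_L''(D)\le-(1-\varepsilon)\frac{35}4cD^{-9/2}$ in the sense of distributions on $(D_0,L/D_0)$.
\end{proposition}

Set $D_1=L/D_0$. Since $\widetilde e_L'\ge0$ and $\widetilde e_L\le0$, integrating twice from $D$ to $D_1$ gives
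\[
\widetilde e_L'(D)\ge(1-\varepsilon)\tfrac52c\big(D^{-7/2}-D_1^{-7/2}\big),\qquad
-\widetilde e_L(D)\ge(1-\varepsilon)c\big(D^{-5/2}-\tfrac72D_1^{-5/2}\big).
\]
Both theorems follow after enlarging $D_0$, so that $D_1/D$ is large. \qed

\section{Long-wavelength estimates on the ground state}\label{sec:gs}

From now on $D$ is large, $L\ge D$, and $\Psi$ is any normalized ground state of $\widetilde H:=H_1+H_2+\widetilde W_D$. We write $\E$ for the expectation with respect to $|\Psi|^2$. Constants $C$ never depend on $L$, $D$ or $\Psi$.

\subsection{A priori bounds}
Let $\rho_{a,k}:=\sum_{i\in\text{slab }a}\re^{-\ri k\cdot x_i}$, and let $\sum^\circ$ denote a sum over pairs of distinct electrons in the same slab.

\begin{lemma}\label{lem:apriori}
For $1\le R\le D$,
\[
\|\nabla\Psi\|^2+\E\sum\nolimits^\circ\frac{\mathbf 1(|x_i-x_{i'}|\le1)}{|\br_i-\br_{i'}|}\le CL^2,\qquad
\sum_{0<|k|\le1/R}\E|\rho_{a,k}|^2\le C\frac{L^4}R .
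\]
\end{lemma}

\begin{proof}
We use a variant of Onsager's smearing argument~\cite{Onsager}. Set $w=\max(w_1,w_2)$. We have $G_L(x,z)=G_L(x,|z|+1)+s_L(x,z)$, where $s_L$ is the periodization in $x$ of the positive function $|\br|^{-1}-(|x|^2+(|z|+1)^2)^{-1/2}$. The latter is at least $|\br|^{-1}/C$ for $|x|\le1$ and $|z|\le2w$. Put
\[
S_{a,k}:=\sum_{i,i'\in\text{slab }a}\re^{-|k||z_i-z_{i'}|}\re^{\ri k\cdot(x_i-x_{i'})}.
\]
The kernel $\re^{-|k||z-z'|}$ is positive definite. On $[-w,w]$, it maps the measure $\frac12\re^{|k|w}(\delta_w+\delta_{-w})$ to $\cosh(|k|z)$, and the measure $\frac12(\delta_w+\delta_{-w}+|k|\,\rd z)$ to $1$. The Cauchy--Schwarz inequality then gives
\[
\Big|\sum_{i\in\text{slab }a}\cosh(|k|z_i)\re^{-\ri k\cdot x_i}\Big|^2\le\re^{2|k|w}S_{a,k},\qquad|\rho_{a,k}|^2\le(1+|k|w)S_{a,k}.
\]
The potentials depending only on the heights are $O(L^2)$ in total, and so are the diagonal terms $i=i'$ which we add to form $S_{a,k}$. Therefore
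\[
\widetilde H\ge-\frac12\Delta+\sum\nolimits^\circ s_L(\br_i-\br_{i'})+\frac\pi{L^2}\sum_{k\ne0}\frac{\re^{-|k|}-\re^{-|k|(D-2w)}}{|k|}(S_{1,k}+S_{2,k})-CL^2.
\]
For $D\ge4w+2$ the fraction is positive, and it is at least $R/C$ when $|k|\le1/R$.

For an upper bound on the energy, take in each slab a Slater determinant of the lowest plane waves times a fixed function of $z$. Its kinetic energy is $O(L^2)$, the mean of $\widetilde W_D$ vanishes, and $G_L^0$ contributes only a non-positive exchange term. Thus $\min\sigma(\widetilde H)\le CL^2$, and the lemma follows.
\end{proof}

\subsection{Rescaling}\label{ssec:scale}
We now measure all lengths in units of $D$, and set
\[
\ell:=\frac LD,\quad\Lambda:=\Lambda_\ell,\quad Z:=\frac{Z_1+Z_2}2,\quad\nu:=ZD^2,\quad h:=(D\nu^3)^{-1/2}=Z^{-3/2}D^{-7/2},\quad K:=(\log D)^2.
\]
We write $X\lesssim Y$ if $X\le C(\log D)^CY$. We write $o(Y)$ for a quantity whose modulus is $\lesssim D^{-\varsigma}Y$ for some $\varsigma>0$, uniformly in $\ell\ge1$. The rescaled Hamiltonian is
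\[
\cH:=\frac D{\nu^2}\widetilde H=-\frac{h^2\nu}2\Delta+U,\qquad
U=\nu^{-2}\sum\nolimits^\circ G_\ell(\br_i-\br_{i'})+\cW(0)+\text{(a function of the heights)},
\]
where
\[
\cW(\bb):=\nu^{-2}\sum_{i\in\text{slab }1}\ \sum_{i'\in\text{slab }2}\frac14\sum_{\pm,\pm}G_\ell^0\big(x_i-x_{i'}-(b_1,b_2),\,1+b_3\pm z_i\pm z_{i'}\big).
\]
Let $\cE(\bb)$ be the ground state energy when $\cW(0)$ is replaced by $\cW(\bb)$. Set $\cE:=\cE(0)$ and $\cW_j:=\partial_{b_j}\cW(0)$.

Let $\X$ be the disjoint union of two copies of $\Lambda$, one for each slab. We regard $x_i$ as a point of $\X$, and introduce the measures
\[
\xi:=\frac1\nu\sum_i\delta_{x_i},\qquad\bar\xi:=\frac{Z_a}Z\,\rd x\quad\text{on the copy }a .
\]
They have the same mass on each copy. We write $\xi(\varphi)=\int\varphi\,\rd\xi$, and norms of fields on $\X$ are those of $L^2(\bar\xi)$. We use the weight $\beta(x):=(1+|x|)^{-3}$, where $|x|$ is the distance to $0$ in $\Lambda$, and $\beta_y:=\beta(\cdot-y)$. It satisfies
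\begin{equation}\label{eq:peetre}
\int_\Lambda\beta\le C,\qquad\beta(x)\beta(x')\le\beta(x+x').
\end{equation}

Let $\Pi_p$ be the projection on the frequencies $|q|\le p$. Lemma~\ref{lem:apriori} becomes
\begin{gather}
\|\nabla\Psi\|^2\le CD^4\ell^2,\qquad\nu^{-2}\,\E\sum\nolimits^\circ\frac{\mathbf 1(|x_i-x_{i'}|\le1/D)}{|\br_i-\br_{i'}|}\le C\frac{\ell^2}D,\label{eq:A1}\\
\E\|\Pi_p(\xi-\bar\xi)\|^2\le Cp\,\frac{\ell^2}D\qquad(1\le p\le D).\label{eq:A2}
\end{gather}
Cut $\Lambda$ into equal squares of side between $\frac1{4D}$ and $\frac1{3D}$, with occupation numbers $n_Q$. By~\eqref{eq:A1}, $\E\sum n_Q^2\le CL^2$. Using $2n_Qn_{Q'}\le n_Q^2+n_{Q'}^2$, we obtain, for every non-increasing $\varphi\ge0$,
\begin{equation}\label{eq:A3}
\E\iint\sum_{R\in\ell\Z^2}\varphi\big(D^{-1}+|x-x'+R|\big)\,\rd\xi\,\rd\xi\le C\ell^2\int_{\R^2}\varphi(|x|)\,\rd x .
\end{equation}
In particular, $\E\iint\beta(x-x')\,\rd\xi\,\rd\xi\le C\ell^2$.

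\subsubsection*{The kernels}
Let $g_0(x):=G_\ell^0(x,1)$, and let $g_1,g_2,g_3$ be the derivatives of $G^0_\ell(x-(b_1,b_2),1+b_3)$ at $\bb=0$. In Fourier variables,
\[
\widehat g_0=2\pi\re^{-|q|}/|q|,\qquad\widehat g_j=-\ri q_j\widehat g_0\quad(j=1,2),\qquad\widehat g_3=-|q|\widehat g_0 .
\]
The derivatives of order at least two of $g_0$, and of order at least one of $g_1,g_2,g_3$, are periodizations of derivatives of order at least two of $|\br|^{-1}$ at height $1$. Hence they are $O(\beta)$.

Fix a radial $\widehat\zeta\in C_c^\infty(\R^2)$, equal to $1$ for $|q|\le1$ and to $0$ for $|q|\ge2$. Let $\zeta_p$ be the convolution kernel with multiplier $\widehat\zeta(q/p)$. We will use the following fact.

\smallskip
\noindent(K) \emph{For $p\ge K$, the pair potentials in $\nu^2\cW(0)$ and $\nu^2\cW_j$ differ from $\zeta_p*g_0$ and $\zeta_p*g_j$ by functions whose first and second $x$-derivatives are $O(D^{-2}\beta)$.}
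\smallskip

Indeed, the heights are $O(1/D)$, and the terms linear in them cancel in the sum over signs. The frequencies $|q|\ge p$ contribute $O(\re^{-p/2}\beta)$.

\subsubsection*{The plasmon modes}
For $q\ne0$, consider the $2\times2$ matrix with entries $2\pi|q|\re^{-|q||a-a'|}Z_{a'}/Z$. It is symmetric for the scalar product with weights $Z_a/Z$. It has eigenvalues $\omega_+^2(q)>\omega_-^2(q)>0$, with real normalized eigenvectors $\mathsf e_\pm$ depending smoothly on $|q|$. The fields
\[
u^{q,\sigma}(x):=\frac1\ell\,\frac q{|q|}\,\re^{\ri q\cdot x}\,\mathsf e_\sigma,\qquad q\in\tfrac{2\pi}\ell\Z^2\setminus\{0\},\quad\sigma=\pm,
\]
form an orthonormal basis of the gradient fields on $\X$. Define $\Omega^2$ by $\Omega^2u^{q,\sigma}=\omega_\sigma^2(q)u^{q,\sigma}$. A field is called \emph{slow} if it is a combination of the $u^{q,\sigma}$ with $|q|\le8K$. By Bernstein's inequality, the derivatives of a slow field $u$ are $\lesssim\|u\|_\infty$.

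\subsection{Deformations of the ground state}
From here on, gradients are taken in the horizontal variables. For a field $u$ on $\X$, we set
\[
\partial_u:=\sum_iu(x_i)\cdot\nabla_i,\qquad A_u:=\partial_u+\frac12\sum_i\dv u(x_i).
\]
If $f$ is a smooth function of finitely many Fourier coefficients of $\xi$, we write
\[
f'(x):=\nabla_x\frac{\delta f}{\delta\xi(x)},\qquad f''(x,x'):=\nabla_x\nabla_{x'}\frac{\delta^2f}{\delta\xi(x)\delta\xi(x')} .
\]
Then $\nabla_if=\nu^{-1}f'(x_i)$ and $\partial_uf=\xi(u\cdot f')$.

Let $u$ be a real slow field whose coefficients are such functions of $\xi$. Let $\cU:=(u(x_i))_i$, and let $M$ be the Jacobian matrix of $\cU$ with respect to all the $x_i$. For small $s$, the map $\Phi_s:=\mathrm{id}+s\,\cU$ is a diffeomorphism of the configuration space. It leaves the heights unchanged and commutes with the permutations within each slab. So
\[
\Psi_s\circ\Phi_s:=\det(1+sM)^{-1/2}\,\Psi
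\]
defines a normalized admissible state.

\begin{lemma}\label{lem:second}
We have $\langle\Psi_s,\cH\Psi_s\rangle=\cE+s^2\cQ(u)+O(s^3)$, where
\begin{gather*}
\cQ(u):=\tfrac12\,\E\Hess U(\cU,\cU)+h^2\nu\,\cT(u),\\
\cT(u):=\tfrac12\|Y\|^2+\operatorname{Re}\langle M\nabla\Psi,Y\rangle+\operatorname{Re}\langle\nabla\Psi,T_2\Psi\rangle,
\end{gather*}
with $Y:=M^T\nabla\Psi+T_1\Psi$, $T_1:=\frac12\nabla\tr M$ and $T_2:=\frac14\nabla\tr M^2$.
\end{lemma}

Here and below, the terms $O(s^3)$ may depend on all the parameters.

\begin{proof}
After a change of variables, the potential energy is $\E\,U\circ\Phi_s$. It is smooth in $s$: for two electrons of the same slab, $|\cU_i-\cU_{i'}|$ is bounded by a multiple of $|x_i-x_{i'}|$, so all $s$-derivatives of the Coulomb term are bounded by multiples of $|\br_i-\br_{i'}|^{-1}$. The vertical kinetic energy does not change. The horizontal one is $\frac12h^2\nu$ times the squared norm of
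\[
(1+sM^T)^{-1}\Big(\nabla\Psi-\tfrac12\Psi\nabla\log\det(1+sM)\Big)=\nabla\Psi-sY+s^2(M^TY+T_2\Psi)+O(s^3).
\]
The term of order $s$ in the total energy vanishes because $\Psi$ is a minimizer.
\end{proof}

The potential part of $\cQ$ is that of a uniform charged fluid, up to a small error.

\begin{lemma}\label{lem:hess}
There is a function $\mathcal R\ge0$ of the configuration, with $\E\mathcal R\lesssim\ell^2D^{-1/3}$, such that for every configuration and every real slow field $u$,
\[
\Hess U(\cU,\cU)\le\langle u,\Omega^2u\rangle+\|u\|_\infty^2\,\mathcal R .
\]
\end{lemma}

\begin{proof}
Set $r=D^{-1/3}$. A pair potential $g$ contributes $\nu^{-2}\nabla^2_xg\,[u(x_i)-u(x_{i'})]^2$ to the Hessian, where $A[v]^2:=v\cdot Av$. We first replace the pair potentials by functions $g_{aa'}(x)$ which do not depend on the heights.

Between the slabs we take $g_{12}=g_{21}=\zeta_{1/r}*g_0$. By (K) and~\eqref{eq:A3}, this contributes $O(\ell^2D^{-2})$ to $\E\mathcal R$.

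Within a slab, $\nabla_x^2G_\ell$ is the periodization of $\nabla_x^2|\br|^{-1}$. We replace it by the periodization $\nabla^2g_{aa}$ of $\nabla^2(\zeta_{1/r}*|x|^{-1})$. For $x\in\R^2$ and $|z|\le r$,
\[
\big|\nabla^2(\zeta_{1/r}*|x|^{-1})\big|\le\frac C{(r+|x|)^3},\qquad
|x|^2\,\Big|\nabla_x^2\big(|\br|^{-1}-\zeta_{1/r}*|x|^{-1}\big)\Big|\le\frac C{|\br|(1+|x|/r)^2}.
\]
Moreover $|u(x_i)-u(x_{i'})|\lesssim\|u\|_\infty|x_i-x_{i'}+R|$ for every $R\in\ell\Z^2$. We use~\eqref{eq:A1} for the pairs closer than $1/D$, and~\eqref{eq:A3} with $\varphi(t)=t^{-1}(1+t/r)^{-2}$ for the others. The contribution to $\E\mathcal R$ is $\lesssim\ell^2(D^{-1}+r)$.

We are left with $\iint\mathsf k\,\rd\xi\,\rd\xi$, where $\mathsf k(x,x'):=\frac12\nabla^2g_{aa'}(x-x')[u(x)-u(x')]^2$. Since $\int\nabla^2g_{aa'}=0$ and $8K\le1/r$, a Fourier computation gives $\iint\mathsf k\,\rd\bar\xi\,\rd\bar\xi=\langle u,\Omega^2u\rangle$. The kernel $\mathsf k$ has frequencies at most $3/r$ in each variable. It also satisfies $\sup_x\int|\mathsf k(x,x')|\,\rd x'\lesssim\|u\|_\infty^2$, because $\min(|x|^2,1)|x|^{-3}$ is integrable on $\R^2$. By Schur's test, replacing $\xi$ by $\bar\xi$ costs $\lesssim\|u\|_\infty^2(\|n\|^2+\ell\|n\|)$, with $n:=\Pi_{3/r}(\xi-\bar\xi)$. Finally, $\E\|n\|^2\le C\ell^2D^{-2/3}$ by~\eqref{eq:A2}.
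\end{proof}

\subsection{The sum rule}
The longitudinal currents are no larger than in the ground state of a harmonic oscillator with frequency $\omega_\sigma$.

\begin{lemma}\label{lem:sum}
Uniformly in $0<|q|\le8K$,
\begin{equation}\label{eq:sum}
\frac12\Big(\|A_{u^{q,\sigma}}\Psi\|^2+\|A_{u^{-q,\sigma}}\Psi\|^2\Big)\le\frac{\omega_\sigma(q)+o(1)}{2h}.
\end{equation}
Moreover, $\sum_\sigma\sum_{0<|q|\le8K}\|(A_{u^{q,\sigma}}-\partial_{u^{q,\sigma}})\Psi\|^2=o(\ell^2/h)$.
\end{lemma}

\begin{proof}
Let $u=\nabla\varphi$ be the real or the imaginary part of $u^{q,\sigma}$, so that $\|u\|_\infty\le C/\ell$. The matrix $M$ is then block diagonal, and $\cT(u)\lesssim\ell^{-2}(\|\nabla\Psi\|^2+\nu\ell^2)\le CD^4$. Since $h^2\nu D^4=O(1/D)$, Lemma~\ref{lem:hess} gives $\cQ(u)\le\frac12\langle u,\Omega^2u\rangle+o(1)$.

Let $\mathfrak h$ be the closed non-negative form of $\cH-\cE$. We have $(\Psi_s-\Psi)/s\to-A_u\Psi$ in $L^2$, and $\mathfrak h[\Psi_s-\Psi]=s^2\cQ(u)+O(s^3)$. Hence $A_u\Psi$ is in the form domain, and $\mathfrak h[A_u\Psi]\le\cQ(u)$. With $X=\xi(\varphi)$, the eigenvalue equation gives
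\[
(\cH-\cE)X\Psi=-h^2A_u\Psi,\qquad\mathfrak h[X\Psi]=\tfrac12h^2\,\E\,\xi(|u|^2).
\]
By the Cauchy--Schwarz inequality for $\mathfrak h$, we get $h^2\|A_u\Psi\|^2\le\cQ(u)^{1/2}\,\mathfrak h[X\Psi]^{1/2}$. We sum over the real and imaginary parts. The values of $\xi(|u|^2)$ add up to $1$, and those of $\langle u,\Omega^2u\rangle$ to $\omega_\sigma^2$. Since $u^{-q,\sigma}=-\overline{u^{q,\sigma}}$, another use of Cauchy--Schwarz proves~\eqref{eq:sum}.

Finally, $A_u-\partial_u=\frac\nu2(\xi-\bar\xi)(\dv u)$. By~\eqref{eq:A2}, the last sum is $\lesssim\nu^2\ell^2/D\le CD^3\ell^2$, whereas $1/h$ is of order $D^{7/2}$.
\end{proof}

Define $P(x):=\sum_\sigma\sum_{0<|q|\le8K}\overline{u^{q,\sigma}(x)}\,\partial_{u^{q,\sigma}}\Psi$. The lemma shows that
\begin{equation}\label{eq:P}
\partial_u\Psi=\int u\cdot P\,\rd\bar\xi\quad\text{for all slow }u,\qquad\int\|P(x)\|^2\,\rd\bar\xi(x)\lesssim\frac{\ell^2}h .
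\end{equation}
The identity holds configuration by configuration, so $u$ may depend on $\xi$.

\section{The trial state: Proof of Proposition~\ref{prop:key}}\label{sec:trial}

Let $\mathcal J:=\{1,2,3\}$ if $Z_1=Z_2$, and $\mathcal J:=\{1,2\}$ otherwise. We fix a direction $j\in\mathcal J$, and look for a deformation $u$ such that $\E\,\partial_u\cW_j+\cQ(u)$ is as negative as possible.

\subsection{Construction of the displacement}
Let $\bg(x,x')$ be the symmetric kernel on $\X^2$ which equals $(\zeta_K*g_j)(x-x')$ for $x$ in the first copy and $x'$ in the second, and which vanishes within each copy. All its derivatives of order at least one are $O(\beta(x-x'))$. Define
\[
\cW^\flat:=\frac12\iint\bg\,\rd\xi\,\rd\xi,\qquad\phi:=\int\bg(\cdot,x')\,\rd\xi(x'),\qquad\mathcal Vu:=\int\nabla_x\nabla_{x'}\bg(\cdot,x')\,u(x')\,\rd\bar\xi(x').
\]
In orthonormal coordinates on the two copies, $\mathcal V$ acts on the modes of frequency $|q|\le K$ as the off-diagonal matrix with entries $Z^{-1}\sqrt{Z_1Z_2}\,|q|^2\widehat g_j(\pm q)$. For $j=1,2$ this matrix is antisymmetric, so it exchanges the directions $\mathsf e_+$ and $\mathsf e_-$. For $j=3$ and $Z_1=Z_2$ it preserves them. Set $\sigma':=-\sigma$ for $j=1,2$, and $\sigma':=\sigma$ for $j=3$. With the convention $q_3:=|q|$, we find that $\mathcal Vu^{q,\sigma}$ equals $u^{q,\sigma'}$ times a number of modulus
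\[
V_j(q):=\frac{\sqrt{Z_1Z_2}}Z\,2\pi|q|\,|q_j|\,\re^{-|q|}.
\]
The constant of the theorems is
\begin{equation}\label{eq:c}
c:=\frac8{35}\sqrt Z\sum_{j\in\mathcal J}\int_{\R^2}\Gamma_j(q)\frac{\rd q}{(2\pi)^2},\qquad
\Gamma_j:=\frac18\sum_{\sigma=\pm}\frac{V_j^2}{\omega_\sigma\omega_{\sigma'}(\omega_\sigma+\omega_{\sigma'})}.
\end{equation}
The functions $\Gamma_j$ are bounded near $0$ and decay exponentially.

Fix a small $\delta>0$. Choose finitely many non-zero even functions $\vartheta_n\in C_c^\infty(\{q_1q_2\ne0\};[0,1])$ with disjoint supports, such that $\omega_\pm$ and $V_j$ vary by a factor at most $1+\delta$ on each support, and
\begin{equation}\label{eq:exhaust}
\sum_n\int\vartheta_n^2\,\Gamma_j\ge(1-\delta)\int\Gamma_j .
\end{equation}
From now on, constants may depend on these functions, except those in the terms $O(\delta)$, which are universal. For $\alpha=(n,\sigma)$, let $\omega_\alpha$, $\omega'_\alpha$ and $V_\alpha$ be the values of $\omega_\sigma$, $\omega_{\sigma'}$ and $V_j$ at a fixed point of the support of $\vartheta_n$. For $y\in\Lambda$, set
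\[
v_y^\alpha:=\frac\ri\ell\sum_q\vartheta_n(q)\re^{-\ri q\cdot y}u^{q,\sigma},\qquad\widetilde v_y^\alpha:=\mathcal Vv_y^\alpha,\qquad m_\alpha:=\sum_q\vartheta_n(q)^2,\qquad\lambda_\alpha:=\frac1{(\omega_\alpha+\omega_\alpha')^2}.
\]
We take $\ell$ large enough that $m_\alpha\ge\ell^2/C$, and $D$ large enough that all the supports lie in $\{|q|\le K\}$.

The fields $v_y^\alpha$ and $\widetilde v_y^\alpha$ are real, and are periodized Schwartz functions centered at $y$. They are thus $O(\beta_y^4)$, together with their derivatives. Plancherel's identity in $y$ gives, for any coefficients $p_y^\alpha$,
\begin{equation}\label{eq:frame}
\Big\|\sum_\alpha\int p_y^\alpha v_y^\alpha\,\rd y\Big\|^2\le\sum_\alpha\int|p_y^\alpha|^2\,\rd y .
\end{equation}
If we replace $v$ by $\widetilde v$, or apply $\Omega$ on the left, the same holds with the additional weights $(1+\delta)^2V_\alpha^2$, or $(1+\delta)^2\omega_\alpha^2$, on the right. Plancherel's identity and Lemma~\ref{lem:sum} also give
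\begin{equation}\label{eq:currents}
\begin{gathered}
\int\|\partial_{v_y^\alpha}\Psi\|^2\,\rd y\le(1+O(\delta)+o(1))\frac{\omega_\alpha m_\alpha}{2h},\\
\int\|\partial_{\widetilde v_y^\alpha}\Psi\|^2\,\rd y\le(1+O(\delta)+o(1))\frac{V_\alpha^2\omega'_\alpha m_\alpha}{2h},
\end{gathered}
\end{equation}
and the same bounds with $A$ in place of $\partial$.

We would like to move the electrons along $v_y^\alpha$ in proportion to the force $-F_y^\alpha$, where
\[
F_y^\alpha:=\partial_{v_y^\alpha}\cW^\flat=\xi(v_y^\alpha\cdot\nabla\phi).
\]
We truncate this displacement where the force is large, and switch it off where the density is far from uniform. The two thresholds are
\[
\kappa:=D^{-13/8},\qquad\eta:=D^{-3/8}.
\]
Note that $\kappa$ is slightly larger than $\sqrt h$, the size of the zero-point fluctuations.

Set $\varrho:=(\zeta_{3K}*(\xi-\bar\xi),\nabla\phi)$. Let $\widetilde\beta:=\beta*\zeta_1^2$, which is a trigonometric polynomial comparable to $\beta$, with derivatives $O(\beta)$. Define
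\[
\Xi_y:=\int_\X\beta_y^4\,|\varrho|^2\,\rd x+\big|(\xi-\bar\xi)(\widetilde\beta(\cdot-y))\big|^2 .
\]
Since $\nabla\phi$ is obtained from $\xi-\bar\xi$ by a bounded Fourier multiplier supported in $\{|q|\le2K\}$, \eqref{eq:A2} gives
\begin{equation}\label{eq:rare}
\eta^{-2}\,\E\int\Xi_y\,\rd y\lesssim\frac{\ell^2}{D\eta^2}=o(\ell^2).
\end{equation}
We say that $y$ is \emph{good} for a configuration if $\Xi_y\le2\eta^2$.

Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\tau$ be smooth and odd, with $0\le\tau'\le1$, $\tau(t)=t$ on $[-1,1]$, and $\tau$ constant on $[2,\infty)$. Our displacement is
\begin{equation}\label{eq:u}
u:=-\sum_\alpha\lambda_\alpha\int_\Lambda f_y^\alpha\,v_y^\alpha\,\rd y,\qquad f_y^\alpha:=\chi\Big(\frac{\Xi_y}{\eta^2}\Big)\,\kappa\,\tau\Big(\frac{F_y^\alpha}\kappa\Big).
\end{equation}
It satisfies $\|u\|_\infty\le C\kappa$. The function $f_y^\alpha$ and its derivatives vanish unless $y$ is good. We set
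\[
\theta_y^\alpha:=\chi(\Xi_y/\eta^2)\,\tau'(F_y^\alpha/\kappa)\in[0,1],\qquad I_\alpha:=\E\int|f_y^\alpha|^2\,\rd y,
\]
and often omit the index $\alpha$.

\subsection{Estimates at good points}

\begin{lemma}\label{lem:good}
Let $y$ be good.
\begin{enumerate}
\item We have $\xi(\beta_y)\le C$. If $\varphi$ has frequencies at most $3K$ and $|\varphi|\le\beta_y^3$, then $|(\xi-\bar\xi)(\varphi)|\le C\eta$.
\item We have $f_y'=\theta_y\widetilde v_y+\mathsf r_y$, where $\mathsf r_y$ is a slow field, and
\[
|\mathsf r_y|\lesssim\eta\beta_y,\qquad|f'_y|+|\nabla f'_y|\lesssim\beta_y,\qquad|f_y''(x,x')|\lesssim\kappa^{-1}\beta_y(x)\beta_y(x').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound comes from the second term of $\Xi_y$. For the next one, write $(\xi-\bar\xi)(\varphi)=\int\varphi\,\zeta_{3K}*(\xi-\bar\xi)$, and note that $\int\beta_y^3|\varrho|\le C\eta$ by Cauchy--Schwarz.

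For the second part, we compute
\[
F_y'=\widetilde v_y+\nabla(v_y\cdot\nabla\phi)+\int\nabla_x\nabla_{x'}\bg(\cdot,x')\,v_y(x')\,\rd(\xi-\bar\xi)(x').
\]
From $\nabla\phi=\zeta_{3K}*\nabla\phi$ and~\eqref{eq:peetre}, we get for each $n\ge1$
\[
\beta_y^2(x)|\nabla^n\phi(x)|\lesssim\int\beta(x-x')\beta_y^2(x')|\varrho(x')|\,\rd x'\le C\eta .
\]
Hence the second term of $F_y'$ and its gradient are $\lesssim\eta\beta_y$. The integrand of the third term and its $x$-gradient are bounded by $C\beta(x-x')\beta_y^4(x')\le C\beta_y(x)\beta_y^3(x')$. By the first part, this term obeys the same bounds.

The kernel $F_y''$ is obtained by applying $\nabla_x\nabla_{x'}$ to $v_y(x)\cdot\nabla_x\bg(x,x')+v_y(x')\cdot\nabla_{x'}\bg(x,x')$. Thus $|F''_y|\le C\beta_y\otimes\beta_y$. Next, $\varrho$ depends on $\xi$ through a convolution kernel which is $\lesssim\beta$ together with its derivatives. By~\eqref{eq:peetre},
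\[
|\Xi_y'|+|\nabla\Xi_y'|\lesssim\beta_y\Big(\eta+\int\beta_y^3|\varrho|\Big)\lesssim\eta\beta_y,\qquad|\Xi_y''|\lesssim\beta_y\otimes\beta_y .
\]
The claimed bounds follow from the chain rule, since $\kappa\le\eta^2$. All the fields involved are gradients with frequencies at most $6K$.
\end{proof}

Two consequences will be useful. First, let $v_*$ be a fixed field. We have
\[
(\partial_{v_*}f_y)'=\nabla(v_*\cdot f_y')+\int f_y''(\cdot,x')\,v_*(x')\,\rd\xi(x'),
\]
and therefore
\begin{equation}\label{eq:dv}
|\partial_{v_*}f_y|\lesssim\xi(\beta_y|v_*|),\qquad|(\partial_{v_*}f_y)'|\lesssim\kappa^{-1}\|v_*\|_{C^1}\,\beta_y .
\end{equation}
Second, if $y$ is good, then $|(\xi-\bar\xi)(v_y^\alpha\cdot v_{y'}^{\alpha'})|\le C\eta\beta(y-y')$. By Schur's test, if the coefficients $p_y^\alpha$ vanish unless $y$ is good, then
\begin{equation}\label{eq:frame2}
\xi\Big(\Big|\sum_\alpha\int p_y^\alpha v_y^\alpha\,\rd y\Big|^2\Big)\le\Big\|\sum_\alpha\int p_y^\alpha v_y^\alpha\,\rd y\Big\|^2+C\eta\sum_\alpha\int|p_y^\alpha|^2\,\rd y .
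\end{equation}
The same holds with $\widetilde v$ in place of $v$.

\subsection{The energy of the trial state}

\subsubsection{The potential energy}
The definition~\eqref{eq:u} ensures that $f_yF_y\ge f_y^2$ for every configuration. By (K) and~\eqref{eq:A3}, $\E|\partial_u(\cW_j-\cW^\flat)|\le C\kappa D^{-2}\ell^2=o(h\ell^2)$. Hence
\begin{equation}\label{eq:gain}
\E\,\partial_u\cW_j\le-\sum_\alpha\lambda_\alpha I_\alpha+o(h\ell^2).
\end{equation}
Since $\kappa^2D^{-1/3}=o(h)$, Lemma~\ref{lem:hess} and~\eqref{eq:frame} give
\begin{equation}\label{eq:pot}
\tfrac12\,\E\Hess U(\cU,\cU)\le\tfrac12(1+\delta)^2\sum_\alpha\lambda_\alpha^2\omega_\alpha^2I_\alpha+o(h\ell^2).
\end{equation}

\subsubsection{The kinetic energy}
We claim that
\begin{equation}\label{eq:kin}
h^2\nu\,\cT(u)\le(1+O(\delta))\,\frac34\,h\sum_\alpha\lambda_\alpha^2V_\alpha^2\omega_\alpha m_\alpha+o(h\ell^2).
\end{equation}
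We need $\cT(u)$ up to $o(\mathsf T)$, where $\mathsf T:=\ell^2/(h\nu)$ is of order $\ell^2D^{3/2}$. Write $M=M_0+M_1$. The matrix $M_0$ is block diagonal, and its blocks are the Jacobian matrices $\nabla u(x_i)$ at frozen $\xi$. The other part is
\[
(M_1)_{ii'}=-\frac1\nu\sum_\alpha\lambda_\alpha\int v_y(x_i)\otimes f_y'(x_{i'})\,\rd y .
\]
By~\eqref{eq:A1}, $\|M_0\nabla\Psi\|^2+\|M_0^T\nabla\Psi\|^2\lesssim\kappa^2D^4\ell^2=o(\mathsf T)$.

\smallskip
\emph{The terms $T_1$ and $T_2$.} The function $\tr M$ is a linear combination of the integrals
\[
\int\big(\nu f_y\,\xi(\dv v_y)+\partial_{v_y}f_y\big)\,\rd y .
\]
At good points, $|\xi(\dv v_y)|\le C\eta$. So Lemma~\ref{lem:good} and~\eqref{eq:dv} give $|(\tr M)'|\lesssim\nu\eta+\nu\kappa+\kappa^{-1}$.

The function $\tr M^2$ is a linear combination of the integrals over $y$ and $y'$ of
\[
\nu f_yf_{y'}\,\xi\big(\tr(\nabla v_y\nabla v_{y'})\big),\qquad f_{y'}\,\partial_{(\nabla v_{y'})v_y}f_y,\qquad(\partial_{v_{y'}}f_y)(\partial_{v_y}f_{y'}).
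\]
These vanish, together with their derivatives, unless both points are good. In that case $\xi(|\nabla v_y||\nabla v_{y'}|)$, $\|(\nabla v_{y'})v_y\|_{C^1}$ and $|\partial_{v_{y'}}f_y|$ are all $\lesssim\beta(y-y')$, by~\eqref{eq:peetre}. Applying $(\cdot)'$ to any of the three expressions therefore gives a field which is $\lesssim(\nu\kappa+\kappa^{-1})\beta(y-y')(\beta_y+\beta_{y'})$.

Since $\nu\kappa\le\nu\eta=Z\kappa^{-1}$, we have shown that $|(\tr M)'|+|(\tr M^2)'|\lesssim\kappa^{-1}$ everywhere. There are $2\nu\ell^2$ electrons, and $(\tr M^2)'$ is a slow field, to which~\eqref{eq:P} applies. Hence
\[
\|T_1\Psi\|^2\lesssim\frac{\ell^2}{\nu\kappa^2}=o(\mathsf T),\qquad
|\langle\nabla\Psi,T_2\Psi\rangle|=\frac1{4\nu}\big|\langle\partial_{(\tr M^2)'}\Psi,\Psi\rangle\big|\lesssim\frac{\ell^2}{\nu\kappa\sqrt h}=o(\mathsf T).
\]

\smallskip
\emph{The terms with $M_1$.} For each configuration,
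\begin{align*}
|M_1^T\nabla\Psi|^2&=\frac1\nu\,\xi\Big(\Big|\sum_\alpha\lambda_\alpha\int(\theta_y\widetilde v_y+\mathsf r_y)\,\partial_{v_y}\Psi\,\rd y\Big|^2\Big),\\
|M_1\nabla\Psi|^2&=\frac1\nu\,\xi\Big(\Big|\sum_\alpha\lambda_\alpha\int v_y\,(\theta_y\,\partial_{\widetilde v_y}\Psi+\partial_{\mathsf r_y}\Psi)\,\rd y\Big|^2\Big),
\end{align*}
where only good points contribute. The terms with $\mathsf r_y$ are negligible. In the first line, Cauchy--Schwarz and $\xi(\beta_y)\le C$ give
\[
\xi\Big(\Big|\int\mathsf r_y\,\partial_{v_y}\Psi\,\rd y\Big|^2\Big)\lesssim\eta^2\int|\partial_{v_y}\Psi|^2\,\rd y .
\]
In the second line, \eqref{eq:P} and Young's inequality give $\int\|\partial_{\mathsf r_y}\Psi\|^2\,\rd y\lesssim\eta^2\ell^2/h$.

To the remaining terms we apply~\eqref{eq:frame2}, \eqref{eq:frame}, the bound $0\le\theta_y\le1$, and~\eqref{eq:currents}. The exchange $\sigma\leftrightarrow\sigma'$ swaps $\omega_\alpha$ and $\omega'_\alpha$, and preserves $\lambda_\alpha$, $V_\alpha$ and $m_\alpha$. So both $\|M_1^T\nabla\Psi\|^2$ and $\|M_1\nabla\Psi\|^2$ are at most
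\[
\frac{1+O(\delta)}{2h\nu}\sum_\alpha\lambda_\alpha^2V_\alpha^2\omega_\alpha m_\alpha+o(\mathsf T).
\]
By Lemma~\ref{lem:second}, $\cT(u)$ is at most $\frac32$ times this quantity. This proves~\eqref{eq:kin}.

\subsubsection{The uncertainty principle}
It remains to show that the fluctuations cannot be small:
\begin{equation}\label{eq:unc}
I_\alpha\ge(1-O(\delta)-o(1))\,\frac{hV_\alpha^2m_\alpha}{2\omega_\alpha'} .
\end{equation}
We may assume that $I_\alpha\le Ch\ell^2$, since otherwise there is nothing to prove. If $\theta_y\ne1$, then $\Xi_y>\eta^2$ or $|f_y|\ge\kappa$. By~\eqref{eq:rare},
\[
\E\int(1-\theta_y)\,\rd y\le o(\ell^2)+\kappa^{-2}I_\alpha=o(\ell^2).
\]
Lemma~\ref{lem:good} gives $\partial_{\widetilde v_y}f_y=\xi(\widetilde v_y\cdot f_y')=\theta_y\|\widetilde v_y\|^2+o(1)$, and we have $\ell^2\|\widetilde v_y\|^2=(1+O(\delta))V_\alpha^2m_\alpha$. Integrating by parts in the configuration space, we obtain
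\begin{align*}
(1-O(\delta)-o(1))V_\alpha^2m_\alpha&\le\E\int\partial_{\widetilde v_y}f_y\,\rd y=-2\operatorname{Re}\int\langle f_y\Psi,A_{\widetilde v_y}\Psi\rangle\,\rd y\\
&\le2I_\alpha^{1/2}\Big(\int\|A_{\widetilde v_y}\Psi\|^2\,\rd y\Big)^{1/2}.
\end{align*}
Together with~\eqref{eq:currents}, this is~\eqref{eq:unc}.

\subsection{Conclusion}
We add~\eqref{eq:gain}, \eqref{eq:pot} and~\eqref{eq:kin}. Since $\lambda_\alpha\omega_\alpha^2\le1$, the total coefficient of $I_\alpha$ is negative for small $\delta$, and we may insert~\eqref{eq:unc}. This yields
\[
\E\,\partial_u\cW_j+\cQ(u)\le h\sum_\alpha V_\alpha^2m_\alpha\Big(-\frac{\lambda_\alpha}{2\omega_\alpha'}+\frac{\lambda_\alpha^2\omega_\alpha^2}{4\omega_\alpha'}+\frac34\lambda_\alpha^2\omega_\alpha+\frac{O(\delta)}{\omega_\alpha\omega_\alpha'(\omega_\alpha+\omega_\alpha')}\Big)+o(h\ell^2).
\]
We may symmetrize the bracket in $\omega=\omega_\alpha$ and $\omega'=\omega_\alpha'$. As $\lambda=(\omega+\omega')^{-2}$, its first three terms become
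\[
-\frac{\lambda(\omega+\omega')}{4\omega\omega'}+\frac{\lambda^2(\omega+\omega')^3}{8\omega\omega'}=-\frac1{8\omega\omega'(\omega+\omega')}.
\]
Moreover $m_\alpha/\ell^2\to(2\pi)^{-2}\int\vartheta_n^2$ as $\ell\to\infty$. Given $\varepsilon$, we choose $\delta$ small, and then $D$ and $\ell$ large. By~\eqref{eq:exhaust}, the displacement $u=u_j$ satisfies
\begin{equation}\label{eq:response}
\E\,\partial_{u_j}\cW_j+\cQ(u_j)\le-(1-\varepsilon)\,h\ell^2\int\Gamma_j\,\frac{\rd q}{(2\pi)^2}.
\end{equation}
For $j\notin\mathcal J$ we take $u_j=0$.

Using $\Psi_s$ as a trial state for $\cE(s\be_j)$, we get
\[
\cE(s\be_j)\le\cE+s\,\E\cW_j+s^2\Big(\tfrac12\,\E\,\partial_{b_j}^2\cW(0)+\E\,\partial_{u_j}\cW_j+\cQ(u_j)\Big)+O(s^3).
\]
We insert this bound, at $s$ and at $-s$, in~\eqref{eq:earnshaw}. The second derivatives of $\cW$ cancel by harmonicity. By~\eqref{eq:response} and~\eqref{eq:c},
\[
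\limsup_{s\to0}\frac{\cE(s\be_3)+\cE(-s\be_3)-2\cE}{s^2}\le-(1-\varepsilon)\,\frac{35}4\,\frac c{\sqrt Z}\,h\ell^2 .
\]
Now $\widetilde e_L(D+sD)=\nu^2D^{-1}L^{-2}\cE(s\be_3)$ up to a constant, and $\nu^2D^{-1}L^{-2}h\ell^2=\sqrt ZD^{-5/2}$. Schwarz's criterion shows that $\widetilde e_L(D)+(1-\varepsilon)cD^{-5/2}$ is concave on $(D_0,L/D_0)$, which is the claim of Proposition~\ref{prop:key}.

It remains to compute $c$ when $Z_1=Z_2$. In this case $\omega_\pm^2=2\pi|q|(1\pm\epsilon)$ with $\epsilon=\re^{-|q|}$. Set $\psi(\epsilon):=\sqrt{1+\epsilon}+\sqrt{1-\epsilon}$. A direct computation gives
\[
\Gamma_3=-\tfrac14\sqrt{2\pi|q|}\,|q|^2\epsilon^2\psi''(\epsilon),\qquad\Gamma_1+\Gamma_2=-\tfrac14\sqrt{2\pi|q|}\,|q|^2\epsilon\,\psi'(\epsilon).
\]
The sum equals $\frac14\sqrt{2\pi|q|}\,\partial_t^2\big(2-\psi(\re^{-t|q|})\big)$ at $t=1$. By~\eqref{eq:cpl} and scaling, its integral against $(2\pi)^{-2}\rd q$ is $\frac12\partial_t^2(c_{\rm pl}t^{-5/2})|_{t=1}=\frac{35}8c_{\rm pl}$. Hence $c=c_{\rm pl}\sqrt Z$. \qed

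\subsection{Perspectives}
We expect Theorem~\ref{th:energy} to be asymptotically an equality when $Z_1=Z_2$. To prove this, one would have to show that~\eqref{eq:unc} is saturated, that is, that the ground state has no static charge inhomogeneities at the scale $D$ beyond the plasmon fluctuations. We are not able to do so, and we prove no lower bound on $e_L(D)$ which is uniform in $L$.

When $Z_1\ne Z_2$, our constant is not the plasmon one, because we discard the response in the vertical direction. It would also be interesting to remove the walls. This requires decay estimates for the many-body density away from a slab, uniformly in $L$.

\begin{thebibliography}{99}
\bibitem{ABH} I. Anapolitanos, M. Badalyan and D. Hundertmark, \emph{On the van der Waals interaction between a molecule and a half-infinite plate}, preprint (2020).
\bibitem{AS} I. Anapolitanos and I. M. Sigal, \emph{Long-range behavior of the van der Waals force}, Comm. Pure Appl. Math. 70 (2017).
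\bibitem{BNPSS} N. Benedikter, P. T. Nam, M. Porta, B. Schlein and R. Seiringer, \emph{Correlation energy of a weakly interacting Fermi gas}, Invent. Math. 225 (2021).
\bibitem{BP} D. Bohm and D. Pines, \emph{A collective description of electron interactions: III}, Phys. Rev. 92 (1953), 609.
\bibitem{BS} M. Bostr\"om and B. E. Sernelius, \emph{Fractional van der Waals interaction between thin metallic films}, Phys. Rev. B 61 (2000), 2204.
\bibitem{CCS} \'E. Canc\`es, L.-L. Cao and G. Stoltz, \emph{A reduced Hartree--Fock model of slice-like defects in the Fermi sea}, arXiv:1807.06960.
\bibitem{CGP} \'E. Canc\`es, D. Gontier and S. Perrin-Roussel, \emph{Kohn--Sham models for encapsulated two-dimensional materials}, arXiv:2606.11785.
\bibitem{CHN} M. R. Christiansen, C. Hainzl and P. T. Nam, \emph{The Gell-Mann--Brueckner formula for the correlation energy of the electron gas: a rigorous upper bound in the mean-field regime}, Comm. Math. Phys. 401 (2023).
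\bibitem{DWR} J. F. Dobson, A. White and A. Rubio, \emph{Asymptotics of the dispersion interaction: analytic benchmarks for van der Waals energy functionals}, Phys. Rev. Lett. 96 (2006), 073201.
\bibitem{DN} N. D. Drummond and R. J. Needs, \emph{van der Waals interactions between thin metallic wires and layers}, Phys. Rev. Lett. 99 (2007), 166401.
\bibitem{Feynman} R. P. Feynman, \emph{Atomic theory of the two-fluid model of liquid helium}, Phys. Rev. 94 (1954), 262.
\bibitem{GG} A. K. Geim and I. V. Grigorieva, \emph{Van der Waals heterostructures}, Nature 499 (2013), 419.
\bibitem{GLM} D. Gontier, S. Lahbabi and A. Maichine, \emph{Density Functional Theory for two-dimensional homogeneous materials}, arXiv:2102.12987.
\bibitem{GLM2} D. Gontier, S. Lahbabi and A. Maichine, \emph{Density functional theory for homogeneous two dimensional materials with magnetic fields}, arXiv:2212.00448.
\bibitem{LT} E. H. Lieb and W. E. Thirring, \emph{Universal nature of van der Waals forces for Coulomb systems}, Phys. Rev. A 34 (1986), 40.
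\bibitem{MS} J. D. Morgan and B. Simon, \emph{Behavior of molecular potential energy curves for large nuclear separations}, Int. J. Quantum Chem. 17 (1980), 1143.
\bibitem{Onsager} L. Onsager, \emph{Electrostatic interaction of molecules}, J. Phys. Chem. 43 (1939), 189.
\bibitem{PS} L. Pitaevskii and S. Stringari, \emph{Uncertainty principle, quantum fluctuations, and broken symmetries}, J. Low Temp. Phys. 85 (1991), 377.
\bibitem{Puff} R. D. Puff, \emph{Application of sum rules to the low-temperature interacting boson system}, Phys. Rev. 137 (1965), A406.
\bibitem{SB} B. E. Sernelius and P. Bj\"ork, \emph{Interaction energy for a pair of quantum wells}, Phys. Rev. B 57 (1998), 6592.
\bibitem{TA} S. L. Tan and P. W. Anderson, \emph{Long-range van der Waals forces between restricted-dimensional metals}, Chem. Phys. Lett. 97 (1983), 23.
\end{thebibliography}

\end{document}
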